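\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spin}{Spin}

\title[Arithmetic reflection groups]{Dimensions and ground fields of arithmetic hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that cocompact arithmetic reflection groups in $\HH^n$ exist only for $n\le 8$, which is sharp. We also prove that the ground field of an arithmetic reflection group has degree at most $5$ if $n=3$, and at most $4$ if $n\ge4$.
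\end{abstract}

\maketitle

\section{Introduction}

By a reflection group we mean a discrete group of isometries of $\HH^n$ which has finite covolume and is generated by reflections. If it is arithmetic, then it preserves a lattice in a quadratic space over a totally real field $k$, called its ground field \cite{Vin67}. For $n\ge4$ it is cocompact exactly when $k\ne\QQ$. Agol showed that the maximal arithmetic reflection groups in $\HH^3$ fall into finitely many conjugacy classes \cite{Agol}, and this was extended to all dimensions in \cite{ABSW,Nik07}. The problem since then has been to find out in which dimensions, and over which fields, these groups occur (see \cite{Bel16}).

Our main theorem says that $[k:\QQ]$ is at most $5$ for $n=3$, at most $4$ for $n=4,5$, at most $3$ for $n=6,7$, at most $2$ for $n=8$, and that $k=\QQ$ for $n\ge9$. Bugaenko constructed cocompact examples up to dimension $8$ \cite{Bug}. So cocompact arithmetic reflection groups exist in $\HH^n$, $n\ge 2$, if and only if $n\le8$.

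The noncompact counterpart of the last statement is Esselmann's theorem that $n\le19$ or $n=21$ \cite{Ess}. In the cocompact arithmetic case, Vinberg's bound $n\le29$ \cite{Vin85} was recently lowered to $n\le15$ by Kolpakov \cite{Kol}, and Belolipetsky had obtained $n\le12$ for reflection groups which are congruence subgroups \cite{Bel11}. The best previous bounds on the degree were $9$ for $n=3$, due to Belolipetsky and Linowitz \cite{BL}, and $25$ in general \cite{Nik11,BL}. For $n=2$, which we do not treat, Linowitz proved the bound $7$ \cite{Lin}. Thus the degree is now at most $7$ in every dimension.

The argument compares two evaluations of the ratio $\Area(\partial P)/\Vol(P)$ for a fundamental polyhedron $P$. An isoperimetric inequality bounds it from below, and Siegel's mass formula computes it. The ratio does not involve the order of the symmetry group of $P$, which is the main source of loss in the spectral method of \cite{Agol,ABSW}. For $n\ge9$ the comparison leaves only $\QQ(\sqrt5)$, and over this field we find a face of $P$ that cannot be compact.

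Several of these ideas have precedents. Mass formulae for definite lattices are used in \cite{Ess}. For orthogonal modular varieties, the volume of the branch divisor is compared with the total volume in \cite{Ma,LW}. The proofs of finiteness in \cite{FH,Rai} exploit the fact that much of a Coxeter polyhedron lies near its walls. Passing to faces goes back to Bugaenko, Borcherds and Allcock \cite{Bug,All06}. The farthest vertex in Lemma \ref{polygon} is a form of Nikulin's method of narrow parts \cite{Nik80}; compare \cite{All12,Kol}.

In the concluding section we give an example of degree $4$ in $\HH^3$. We have not been able to decide whether degree $5$ occurs.

\section{Area and volume of acute-angled polyhedra}

Let $\omega_n$ be the volume of the unit $n$-sphere. For a compact polyhedron $P\subset\HH^n$ put
$$R(P)=\frac{\omega_n}{\omega_{n-1}}\cdot\frac{\Area(\partial P)}{\Vol(P)}.$$

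\begin{lemma}\label{iso}
Let $P\subset\HH^n$ be a compact convex polyhedron with dihedral angles at most $\pi/2$. Then $(n-1)\Vol(P)<\lambda_n\Area(\partial P)$, where $\lambda_3=0.85$, $\lambda_9=\lambda_{10}=0.751$, and $\lambda_n=1$ otherwise.
\end{lemma}

\begin{proof}
Let $\rho$ be the distance from an interior point, $\xi=\nabla\rho$ and $T=\tanh\rho$. On a facet with outward normal $\nu$, put $c=\langle\xi,\nu\rangle\in(0,1]$ and $\xi'=\xi-c\nu$. Since $\Div(T\xi)>n-1$,
\begin{equation}\label{div}
(n-1)\Vol(P)<\int_{\partial P}Tc.
\end{equation}
This gives the inequality with constant $1$.

To improve it, let $\sigma=1/\sqrt2$, and consider the tangent field $Y=T^2(c-\sigma)\xi'$ on each facet. Along a ridge with dihedral angle $\alpha$, the component of $-\xi$ normal to the ridge has some length $l\le1$. It makes angles $\alpha_1,\alpha_2\ge0$ with the two facets, where $\alpha_1+\alpha_2=\alpha$. The two outward fluxes of $Y$ add up to $T^2l\sum_i(l\sin\alpha_i-\sigma)\cos\alpha_i$. This is at most $0$, because
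$$\sum_i\sin\alpha_i\cos\alpha_i=\sin\alpha\cos(\alpha_1-\alpha_2)\le\sin\alpha\cos\tfrac{\alpha_1-\alpha_2}2=\sin\tfrac\alpha2\sum_i\cos\alpha_i .$$
Hence $\int_{\partial P}\Div Y\le0$.

The Hessian of $\rho$ is $\coth\rho$ times the metric on $\xi^\perp$. So on a facet we have $\Div\xi'=(n-2+c^2)/T$, $\xi'(c)=-c(1-c^2)/T$ and $\xi'(T)=(1-T^2)(1-c^2)$. For $\kappa>0$ we get
$$Tc-\kappa\Div Y=Tg(c)+T(1-T^2)h(c),$$
where
$$g(c)=c-\kappa\bigl(2c^3-\sigma c^2+(n-3)c-(n-2)\sigma\bigr),\qquad h(c)=2\kappa(1-c^2)(\sigma-c).$$
As $T(1-T^2)\le2(1-T)$ and $h\le2\kappa\sigma$, this expression is at most the larger of $\max_{[0,1]}g$ and $4\kappa\sigma$. For $n=3,9,10$ take $\kappa=0.3,\,0.12,\,0.11$. The maxima of the cubic $g$ are then less than $0.848,\,0.7505,\,0.747$, and $4\kappa\sigma<\lambda_n$. Now integrate over $\partial P$ and use \eqref{div}.
\end{proof}

We record the resulting lower bounds:
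\begin{equation}\label{lower}
\begin{array}{c|cccccc}
 &n=3&n\ge4&n\ge6&n\ge8&n=9&n=10\\ \hline
R(P)>&3.69&4&16/3&6.4&9.15&9.7
\end{array}
\end{equation}

\section{Reduced lattices}

Let $k$ be totally real, of degree $d\ge2$ and discriminant $D$, with ring of integers $\OO$. Let $(V,Q)$ be a quadratic space over $k$ of dimension $n+1\ge4$, which has signature $(n,1)$ at one real place and is positive definite at the others. Put $B(x,y)=Q(x+y)-Q(x)-Q(y)$. A local lattice is \emph{unimodular} if $Q$ is integral on it and $\det B$ is a unit. We write $\langle c_1,\dots,c_r\rangle$ for the form $\sum c_ix_i^2$. For background see \cite{OM}.

A \emph{root} of a lattice $L\subset V$ is a vector $x\in V$, with $Q(x)$ totally positive, whose reflection preserves $L$. The mirrors of the roots cut $\HH^n$ into \emph{chambers}, which have dihedral angles at most $\pi/2$. We call $L$ \emph{reflective} if the chambers are compact.

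For a prime $\p$ of norm $q$, with uniformizer $\varpi$ and valuation $v$, put
$$M_\p=\{x\in L_\p: B(x,L_\p)\subset\p,\ Q(x)\in\p\}.$$

\begin{definition}
The lattice $L$ is \emph{reduced} if $Q(L)\subset\OO$ and, for every $\p$, the lattice $M'_\p=\{x\in M_\p:B(x,M_\p)\subset\p^2,\ Q(x)\in\p^2\}$ equals $\p L_\p$. Its \emph{residue forms} are $Q$ on $L_\p/M_\p$ and $\varpi^{-1}Q$ on $M_\p/\p L_\p$. Their dimensions are denoted $a=a_\p$ and $b=b_\p$.
\end{definition}

So $a+b=n+1$, and neither residue form vanishes at a nonzero vector of the radical of its bilinear form. Replacing $(L_\p,Q)$ by $(M_\p,\varpi^{-1}Q)$ exchanges the two residue forms and does not change the orthogonal group.

\begin{lemma}\label{reduced}
An arithmetic reflection group with ground field $k$ preserves a reduced reflective lattice $L$. For each root of $L$ and each $\p$, some multiple $x$ of the root satisfies either $x\in L_\p$ and $v(Q(x))=0$, or $x\in M_\p$ and $v(Q(x))=1$.
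\end{lemma}

In the second case we call the root \emph{long at} $\p$.

\begin{proof}
By \cite{Vin67} the group preserves a lattice in some $V$ as above. It is cocompact, since $d\ge2$. Take an invariant lattice $L$ which is maximal subject to $Q(L)\subset\OO$. The lattice $\p^{-1}M'_\p$ is invariant, contains $L_\p$, and has integral $Q$. So $L$ is reduced.

Scale a root $x$ to be primitive in $L_\p$. Then $B(x,L_\p)\subset Q(x)\OO_\p$. If $Q(x)$ is not a unit, this gives $x\in M_\p$. The reflection also preserves $M_\p$, in which $x$ is primitive, so $B(x,M_\p)\subset Q(x)\OO_\p$. As $x\notin M'_\p$, we have $v(Q(x))=1$.
\end{proof}

For $n$ odd, let $E=k\bigl(\sqrt{(-1)^{(n+1)/2}\det B}\,\bigr)$. Write the discriminant of $E/k$ as $\prod\p^{f_\p}$, and let $f$ be its norm. Put $\theta_0=0$, and $\theta_j=1+q^{-\lfloor j/2\rfloor}$ for $j\ge1$.

\begin{lemma}\label{density}
Let $L$ be reduced. Then $\det B$ has valuation $b+e$ on $L_\p$, where $e=0$ if $a,b$ are both even, $e=f_\p-1$ if both are odd, and $e=v(2)$ if $n$ is even. For $n$ odd, $\p$ ramifies in $E$ exactly when $a,b$ are odd.

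The density at a unit $u$ of the image under $Q$ of the Haar probability measure of $L_\p$ is at most $\theta_a$. For $a$ even it equals $1\mp q^{-a/2}$, according as the first residue form is split or not.
\end{lemma}

\begin{proof}
For odd $\p$ this follows from the Jordan splitting, the number of points on a quadric over a finite field, and Hensel's lemma.

Let $\p$ divide $2$. Lifting the nondegenerate parts of the residue forms gives $L_\p=L_0\perp L_1\perp L_2$. Here $(L_0,Q)$ and $(L_1,\varpi^{-1}Q)$ are unimodular, of ranks $2\lfloor a/2\rfloor$ and $2\lfloor b/2\rfloor$. The lattice $L_2$ has one basis vector with $v(Q)=0$ if $a$ is odd, one with $v(Q)=1$ if $b$ is odd, and $B(L_2,L_2)\subset\p$. If $L_2$ has rank two, its form is Eisenstein, so it is a unit times the norm form of the integers of a ramified quadratic extension. The discriminants of $L_0$ and $L_1$ define unramified extensions. This proves the first two assertions. For $a$ even, all solutions of $Q=u$ are smooth modulo $\p$, and the density is found as before.

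Suppose that $a,b$ are odd. Squaring is a bijection of the residue field, so the vectors whose $L_0$-component is nonzero modulo $\p$ contribute $1-q^{1-a}$. For the other vectors, the norm form must take a unit value. It does so with density at most $2$, since the norm maps units onto a subgroup of index two. The total is at most $1+q^{1-a}\le\theta_a$.

Suppose that $a$ is odd and $b$ is even, so that $n\ge4$. The density is $\int\psi(-\tau u)G(\tau)\,d\tau$, where $\psi$ is an additive character of conductor $\OO_\p$ and $G(\tau)=\int_{L_\p}\psi(\tau Q)$. The range $|\tau|\le1$ contributes $1$. For $|\tau|=q$ the factor of $G$ coming from $L_2$ vanishes, again because squaring is bijective. For $|\tau|=q^j$ we have $|G|\le q^{b/2-jn/2}$. So the density is at most
$$1+\sum_{j\ge2}(q^j-q^{j-1})q^{b/2-jn/2}\le1+q^{b/2+2-n}\le\theta_a.\qedhere$$
\end{proof}

\section{The area of the mirrors}

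Let $s$ and $t$ be the $2$-ranks of the class group and the narrow class group of $k$. Let $S\subset k^*/k^{*2}$ consist of the totally positive classes with even valuation at every prime. Then $|S|=2^t$. Indeed, both $S$ and the $2$-torsion of the narrow class group map onto the group of ideal classes whose square is narrowly principal. In both cases the order of the kernel is the index of the squares in the totally positive units.

Put $A_n=2^{\lfloor(n-1)/2\rfloor}\omega_n$. For a reduced lattice define
$$c_\p=q^{-b/2}\theta_a+q^{-a/2}\theta_b,$$
multiplied by $q^{(1-f_\p)/2}$ if $a$ and $b$ are both odd.

\begin{theorem}\label{mass}
If $L$ is reduced and reflective, with chamber $P$, then
$$R(P)\le2^tA_n^d\,D^{-n/2}\prod_\p c_\p.$$
For even $a$ or $b$, one may replace $\theta_a$ or $\theta_b$ by the exact density of Lemma \ref{density}.
\end{theorem}

\begin{proof}
Let $\Gamma$ be a torsion-free subgroup of finite index in the reflection group of $L$. Let $m$ run over representatives of the totally positive square classes, and let $\mathcal R_m$ be the set of roots with $Q=m$. Each mirror $H_x$ has two roots $\pm x$ in $\bigcup\mathcal R_m$, and each facet lies on two chambers. Hence
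\begin{equation}\label{unfold}
\frac{\Area(\partial P)}{\Vol(P)}=\sum_m\ \sum_{x\in\Gamma\backslash\mathcal R_m}\frac{\Area(\Gamma_x\backslash H_x)}{\Vol(\Gamma\backslash\HH^n)}.
\end{equation}

The inner sum is given by Siegel's formula \cite{Sie,Weil}. We recall the derivation in order to fix the constants. Give the quadric $Q=m$, at each place $w$, the measure
$$\mu_w=|m|_w^{(1-n)/2}\,|\det B|_w^{1/2}\,|dx/dQ|_w .$$
It is independent of the basis, and is unchanged when $x$ or $Q$ is rescaled together with $m$. By the product formula, $D^{-n/2}\prod\mu_w$ is the Tamagawa measure.

As $n\ge3$, the groups $G=\Spin(V)$ and $G_x=\Spin(x^\perp)$ have Tamagawa number $1$ and satisfy strong approximation. Moreover $G$ is transitive on the quadric, both locally and globally. The inner sum does not depend on $\Gamma$, so we may take $\Gamma=G(k)\cap U$ for a small compact open subgroup $U$ of the finite adelic group. The $\Gamma$-orbits in $\mathcal R_m$ then correspond to the $U$-orbits in $\prod\mathcal R_{m,\p}$, where $\mathcal R_{m,\p}$ is the set of local solutions whose reflection preserves $L_\p$. The covolume of $\Gamma_x$ divided by that of $\Gamma$ equals $\Vol(U)/\Vol(U_x)$, which is the measure of the orbit $Ux$.

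At a definite place the quadric has measure $2^{(n-1)/2}\omega_n$. At the indefinite place, passing from the groups to $H_x$ and $\HH^n$ introduces the measure of the sphere of solutions orthogonal to a point of $\HH^n$, which is $2^{(n-1)/2}\omega_{n-1}$. So \eqref{unfold} becomes
\begin{equation}\label{exact}
R(P)=\bigl(2^{(n-1)/2}\omega_n\bigr)^dD^{-n/2}\sum_m\prod_\p\mu_\p(\mathcal R_{m,\p}).
\end{equation}

By Lemmas \ref{reduced} and \ref{density}, the local factor is at most $q^{-(b+e)/2}\theta_a$ if $v(m)$ is even. Applying Lemma \ref{density} to $(M_\p,\varpi^{-1}Q)$, it is at most $q^{-(a+e)/2}\theta_b$ if $v(m)$ is odd. At most $2^t$ classes $m$ have given parities at all primes. Finally, $\prod q^{-e/2}=2^{-d/2}$ when $n$ is even.
\end{proof}

{\bf Remark:} As a check on the constants, the Coxeter tetrahedron $[3,5,3]$ has area $\pi/3$ and volume $0.03905\ldots$, so $R=42.12\ldots$. Here $D=5$ and $f=11$, and \eqref{exact} gives $(4\pi^2)^25^{-3/2}11^{-1/2}\cdot\frac{10}{11}\cdot\zeta_k(2)/\zeta_E(2)=42.12\ldots$.

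\section{Discriminant bounds}

Put $C(2)=3/2$, $C(3)=7/6$, and $C(q)=1+q^{-2}$ for $q\ge4$. Then $c_\p\le C(q)$ always. This is clear if $ab=0$, and otherwise monotonicity reduces it to $(a,b)=(2,2),(3,1),(4,1)$; note that $f_\p\ge2$ at a ramified dyadic prime. With $X=\log D$ and $\Lambda=\sum_\p\log C(q)$, Theorem \ref{mass} gives
\begin{equation}\label{Phi}
\log R(P)\le t\log2+d\log A_n-\tfrac n2X+\Lambda.
\end{equation}

We control $t$ and $\Lambda$ by an unconditional inequality of Odlyzko. Let $H(x)=\frac16(2-x)(2+\cos\pi x)+\frac1{2\pi}\sin\pi x$ on $[0,2]$, let $H(x)=0$ for $x>2$, and put
$$w(q)=4\log q\sum_{j\ge1}\frac{H(\frac j4\log q)}{1+q^j}.$$

\begin{theorem}[\cite{Odl}, Table 4, $b=4$]\label{odl}
A number field $F$ of signature $(r_1,r_2)$ satisfies
$$\log|D_F|\ge3.593\,r_1+5.616\,r_2-10.667+\sum_{\mathfrak P}w(N\mathfrak P).$$
\end{theorem}

We have $w(q)\ge\frac12w(q^2)\ge0$. Some values, rounded down, are
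$$\begin{array}{c|ccccccccccc}
q&2&3&4&5&7&8&9&16&25&49&64\\ \hline
w&1.63&1.28&1.06&.90&.68&.60&.54&.28&.16&.057&.036
\end{array}$$
Direct evaluation gives the following inequalities for prime powers $q$; the last is immediate for $q\ge71$.
\begin{equation}\label{primes}
\begin{aligned}
\log C(q)&\le0.25\,w(q)&&(q\le100),\\
\log C(q)&\le0.49\,w(q^2)&&(q\le8),\\
\log C(q)&\le0.07\,w(q)&&(9\le q\le100),\\
\log(1+3/q)&\le0.56\,w(q)+0.01\log q&&(\text{all }q).
\end{aligned}
\end{equation}
The primes of $k$ with $q>100$ contribute at most $0.01d$ to $\Lambda$. Those with $q\ge9$ contribute at most
$$d\Bigl(\frac1{4\cdot16^2}+\frac1{2\cdot9^2}+\frac1{2\cdot25^2}+\frac1{2\cdot49^2}+\sum_{p\ge11}\frac1{p^2}\Bigr)<0.039d.$$

\begin{lemma}\label{fields}
Put $Z_1=3.593d-10.667\cdot2^{-s}$ and $Z_2=2.808d-10.667\cdot2^{-t}$. Then
\begin{enumerate}
\item $\Lambda\le\frac14(X-3.593d+10.667)+0.01d$;
\item $X\ge Z_i$ and $X-\Lambda\ge Z_i-0.039d$, for $i=1,2$;
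\item $t\le s+d/2$;
\item $t\log2\le\frac12X-0.123d+1.224$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Theorem \ref{odl} to $k$. For (2), apply it to the maximal subextensions of exponent two of the Hilbert class field and of the narrow Hilbert class field. They have degrees $2^s$ and $2^t$ over $k$, the first is totally real, and all residue degrees over $k$ are at most two. Part (3) is the theorem of Armitage and Fr\"ohlich \cite{AF}.

For (4) we count small representatives of the classes in $S$, an idea taken from \cite{BST}. Let $\delta=D^{1/d}$ and $\lambda=5/4$. If $m\in S$ and $(m)=\mathfrak a^2$, then $\mathfrak a^{-1}$ with the form $\Tr(mx^2)$ is a Euclidean lattice of covolume $\sqrt D$. By Poisson summation, $\sum_xe^{-\lambda\Tr(mx^2)/\delta}\ge(\pi/\lambda)^{d/2}$. For $x\neq0$, the totally positive integer $\beta=mx^2$ determines the class of $m$ and $\pm x$. Hence
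$$2^t\bigl((\pi/\lambda)^{d/2}-1\bigr)\le2\sum_{\beta\gg0}e^{-\lambda\Tr\beta/\delta}.$$
By Graham and Vaaler \cite{GV}, the function $e^{-\lambda x}\mathbf 1_{x\ge0}$ on $\RR$ has an entire majorant $\Psi$, with integral $(1-e^{-\lambda})^{-1}$, whose Fourier transform vanishes outside $(-1,1)$. Sum $\prod_j\Psi(\beta_j/\delta)$ over $\beta\in\OO$, where the $\beta_j$ are the conjugates of $\beta$. A nonzero element of the inverse different has a conjugate of absolute value at least $1/\delta$. So Poisson summation leaves only the term $\sqrt D(1-e^{-\lambda})^{-d}$. For $d\ge2$ this gives $2^t\le3.4\,e^{-0.123d}\sqrt D$.
\end{proof}

\section{Faces of polyhedra over $\QQ(\sqrt5)$}

In this section $k=\QQ(\sqrt5)$, $\phi=(1+\sqrt5)/2$, and $\varpi=2+\phi=\phi\sqrt5$. The subscript $5$ refers to the prime $\varpi$. Note that $\phi\equiv3\bmod\varpi$, and that $-1$ is a square in $k_5$. Our aim is the following.

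\begin{theorem}\label{golden}
Let $L$ be reduced. Suppose that either $n=9$, all $b_\p\le1$, and $b_3b_5=0$; or $n=10$ and $\sum_\p b_\p\le1$. Then $L$ is not reflective.
\end{theorem}

We begin with a statement about polygons.

\begin{lemma}\label{polygon}
Let $V'$ be a quadratic space over $k$, of signature $(2,1)$ and definite at the other real place, with $V'_5\cong\langle1,1,1\rangle$. There is no compact right-angled polygon whose sides have outward normals $w_i\in V'$ with $Q(w_i)=1$ and $B(w_i,w_j)\in\OO$.
\end{lemma}

\begin{proof}
Put $\beta_{ij}=-B(w_i,w_j)$. Fix an interior point $o$, and number the sides so that sides $2$ and $3$ meet at a vertex farthest from $o$. If they have lengths $l_2,l_3$, then $\beta_{13}=2\cosh l_2$ and $\beta_{24}=2\cosh l_3$. The feet of the perpendiculars from $o$ to their lines are at distances $x\ge l_2/2$ and $y\ge l_3/2$ from the vertex. The two feet, the vertex and $o$ form a quadrilateral with three right angles, so $\sinh x\sinh y<1$. Therefore
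\begin{equation}\label{far}
(\beta_{13}-2)(\beta_{24}-2)<16.
\end{equation}
The Gram determinant of $w_1,\dots,w_4$ vanishes, which says that
\begin{equation}\label{gram}
(\beta_{13}^2-4)(\beta_{24}^2-4)=4\beta_{14}^2.
\end{equation}

Let $\beta$ be $\beta_{13}$ or $\beta_{24}$. Then $\beta>2$, and its conjugate lies in $(-2,2)$. By Witt's theorem $w_i^\perp\cong\langle1,1\rangle$ over $k_5$, so $\beta^2-4$ is a square in $k_5$. The smallest candidates for $\beta$ are $\phi^2,\,2\phi,\,2+\phi,\,\phi^3$. The first two have $\beta^2-4\equiv2\bmod\varpi$, so $\beta\ge2+\phi$.

Since $2$ is prime, \eqref{gram} shows that one of the two numbers is $2c$ with $c\in\OO$. The smallest candidates for $c$ are $\phi,\,\phi^2,\,\phi^3,\,2\phi^2,\,1+3\phi,\,\phi^4$. For $c=\phi^2$ the number $c^2-1$ has valuation one, and for $c=\phi,\phi^3,2\phi^2$ it is $3$ modulo $\varpi$. So $2c\ge2+6\phi$. Now \eqref{far} leaves only the pair $2+\phi,\ 2+6\phi$. The left side of \eqref{gram} is then $12\phi^5(1+5\phi)$. This is not a square, since $1+5\phi$ has norm $-19$.
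\end{proof}

The narrow class number of $k$ is one. So we fix a totally positive generator for each prime, and by Lemma \ref{reduced} we scale each root $r$ so that $r\in L$ and $Q(r)$ is the product of the primes at which $r$ is long. If $Q(r)=1$ we call $r$ \emph{short}. We write $A_1,A_2,H_2,H_3,H_4$ also for the lattices spanned by short roots with these diagrams. The lattice $H_4$ is unimodular. The lattice $H_2$ has a basis $e,e'$ with $B(e,e')=-\phi$, and is unimodular away from $\varpi$. At $\varpi$ it has the orthogonal basis $e$, $\e=\phi(2e'+\phi e)$, with $Q(\e)=\varpi$.

\begin{lemma}\label{embed}
Let $L$ be reduced, with all $a_\p\ge4$. Let $K$ be a totally positive definite lattice of rank less than $n$ which embeds in every $L_\p$. Then $K$ embeds in $L$, and the embedding at $\varpi$ can be prescribed up to an isometry of $L_5$.
\end{lemma}

\begin{proof}
By the theorems of Hasse--Minkowski and Witt, this holds for some lattice in the genus of $L$. Each $L_\p$ splits off a hyperbolic plane, so its spinor norms include all units. As the narrow class number is one and $V$ is indefinite, the genus has a single class \cite[102:7, 104:5]{OM}.
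\end{proof}

To apply this, note that by Hensel's lemma $L_\p$ contains every unimodular lattice of rank less than $a_\p$.

For the rest of the section, assume that $L$ is as in Theorem \ref{golden} and is reflective. We recall the description of faces \cite{Vin85}. A nonempty intersection of mirrors is spanned by a face $F$ of some chamber. The simple roots of the chamber which are orthogonal to $F$ form a spherical diagram $\Sigma$, and are a simple system for all the roots orthogonal to $F$. Each facet of $F$ is given by a further simple root $r$, and its normal in $F$ is the projection $r'$ of $r$ to $\Sigma^\perp$. The roots of the facets through a vertex of $F$ form, together with $\Sigma$, a spherical diagram. Over $k$ the possible labels are $3,4,5,6,10$, and roots joined by an odd label have the same norm. A connected spherical diagram containing a label $5$ is $H_2$, $H_3$ or $H_4$.

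We shall use sublattices $K=H_2\perp H_2\perp H_2\perp K_0$ of $L$, where $K_0$ is $0$, $A_1\perp A_1$, $A_2$ or $H_3$. Let $e_i,\e_i$ be the above vectors in the $i$-th copy of $H_2$. Call $K$ \emph{free} if $\e_1,\e_2,\e_3$ are independent in $L_5/M_5$. Call it \emph{tied} if they satisfy just one relation there, with all three coefficients nonzero.

In both cases, the three copies of $H_2$ are components of the diagram $\Sigma$ of a face spanning $K^\perp$. Indeed, the component containing one of them is spanned by components of $K$. It is not $H_3$, which has no root orthogonal to $H_2$. It is not $H_4$: there the roots orthogonal to $H_2$ form another $H_2$, and unimodularity would give a relation between two of the $\e_i$. It is not $I_2(10)$, since a root of norm $\varpi$ in that plane would give $\e_i\in M_5$.

Consider any face $F$ whose diagram consists of these three components and a remainder $\Sigma_0$. Say that a facet $r$ of $F$ has \emph{colour} $i$ if $r$ is joined to the $i$-th copy of $H_2$. In that case $r$ is short, and it is joined to exactly one of the six nodes, by a label $3$. Two facets of the same colour never meet.

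\begin{lemma}\label{euler}
If $\dim F\ge3$, then $F$ has an uncoloured facet.
\end{lemma}

\begin{proof}
Otherwise the facets at each vertex have distinct colours, so $\dim F=3$. Their roots lie in distinct components of the diagram of the vertex, so $F$ is right-angled. The sides of each facet of $F$ alternate in colour. As there are no hyperbolic rectangles, each facet has at least six sides. This contradicts Euler's formula.
\end{proof}

\begin{lemma}\label{plane}
Let $K$ be free. Suppose that $\Sigma_0$ has at most two nodes and no label $5$, and that the orthogonal projection to its span preserves $L_5$. Then $\dim F\ne2$.
\end{lemma}

\begin{proof}
Suppose that $V'=\Sigma^\perp$ has dimension three. Choose $y_i\in L_5$, orthogonal to $\Sigma_0$, with $B(y_i,\e_j)=\delta_{ij}$. Their projections to $V'$ satisfy $Q(y_i')\equiv-1/(4\varpi)$ and $B(y_i',y_j')\equiv0$ modulo $\OO_5$, for $i\ne j$. So they span a lattice $N$ on which $\varpi Q\cong\langle1,1,1\rangle$. A vector of $L_5\cap V'_5$ pairs integrally with $N$, so it lies in $\varpi N$. Subtracting a combination of the $y_i$ from any vector of $L_5$, we see that $L_5$ projects into $N$.

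Let $r$ be an uncoloured side. Then $r'\in L_5$, so $r'\in\varpi N$ and $v(Q(r'))\ge1$. If $r$ were long at $\varpi$, we would have $r'\in\varpi^2N$ and $v(Q(r'))\ge3$. On the other hand, $Q(r')/Q(r)$ is the ratio of the Gram determinants of the unit normals for $\Sigma_0\cup\{r\}$ and for $\Sigma_0$. For a spherical diagram with at most three nodes, this determinant has valuation one if there is a component $H_2$, and zero otherwise. Hence $r$ is not long at $\varpi$, and it is joined by a label $5$ to an isolated node $\alpha$ of $\Sigma_0$. If $r$ and $\alpha$ were long at another prime $\p$, they would span a nondegenerate plane in $M_\p/\p L_\p$, contrary to $b_\p\le1$. So they are short.

Thus there are three kinds of side. In the table, $\alpha$ is a short isolated node of $\Sigma_0$.
$$\begin{array}{l|c|c}
r\text{ is joined to}&Q(r')&w\\ \hline
\text{one }H_2\text{, forming }H_3&1/\varpi&r'\\
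\text{one }H_2\text{ and }\alpha\text{, forming }H_4&1/(4\phi^2\varpi)&2\phi r'\\
\alpha\text{ only, forming }H_2&\varpi/(4\phi^2)&2\phi r'/\varpi
\end{array}$$
In each case $\varpi Q(w)=1$, $w\in N$, and $w\in L_\p$ for all $\p\ne(\varpi)$. So the values of $\varpi B$ on these normals lie in $\OO$.

Finally, consider the diagram of a vertex of $F$. The root of each of the two sides is either an endpoint of an edge labelled $5$ whose other endpoint is in $\Sigma_0$, or is attached to an edge labelled $5$ in $\Sigma$. A diagram $H_3$ or $H_4$ has only one such edge, with only one node attached to it. So the two roots lie in different components, and $F$ is right-angled. This contradicts Lemma \ref{polygon} for $(V',\varpi Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{golden}]
Write $L_5=U$ if $b_5=0$, and $L_5=U\perp\langle\varpi u\rangle$ if $b_5=1$, with $U$ unimodular and $u$ a unit. Let $I_j=\langle1,\dots,1\rangle$ have rank $j$ over $\OO_5$. Call $U$ \emph{standard} if it is some $I_j$. In each rank there is one other unimodular lattice. At $\varpi$, the lattices $A_1\perp A_1$ and $H_3$ are standard and $A_2$ is not. Since $I_2$ is a hyperbolic plane, it contains $\langle\varpi c\rangle$ primitively for every unit $c$, with complement $\langle-\varpi c\rangle$. In particular $I_9$ contains three copies of $H_2$ freely.

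In each of the cases below, $K$ embeds in $L_\p$ for all $\p\ne(\varpi)$. Indeed $K_\p$ lies in a unimodular lattice of rank less than $a_\p$; here we use that $A_2$ lies in one of rank three at $3$, and that $H_3\subset H_4$ at $2$. The only exception is $K_0=A_1\perp A_1$ at $2$. There the complement of the three copies of $H_2$ splits off two binary unimodular lattices, and each represents $1$. So Lemma \ref{embed} applies.

\smallskip
Case 1: $n=9$, and $b_5=0$ or $U$ is standard. Take $K$ free with $K_0=0$. Its face has dimension three, so it has an uncoloured facet $\alpha$ by Lemma \ref{euler}. The projection to the line of $\alpha$ preserves $L_5$, because the reflection in $\alpha$ does. This contradicts Lemma \ref{plane} with $\Sigma_0=\{\alpha\}$.

\smallskip
Case 2: $n=10$ and $b_5=0$. Then $L_5\cong I_9\perp(K_0)_5$, for $K_0=A_1\perp A_1$ or $K_0=A_2$. Take $K$ free accordingly. Its face has dimension two, contrary to Lemma \ref{plane}.

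\smallskip
Case 3: $b_5=1$, and either $n=9$ with $U$ nonstandard, or $n=10$ with $U$ standard. Take $K_0=A_2$ or $K_0=H_3$ respectively. Then $U\cong I_3\perp(K_0)_5\perp I_4$. Let $\e$ be $\e_1+\e_2+\e_3$ or $\e_1+\e_2+2\e_3$. These have norms $3\varpi$ and $6\varpi$, and we choose the one with $\OO_5\e\cong\langle\varpi u\rangle$. Embed $K_5$ as follows. The $e_i$ span $I_3$, the lattice $K_0$ goes to itself, and $\e$ spans $\langle\varpi u\rangle$. The complement of $\e$ in the span of the $\e_i$ goes primitively into $I_4=I_2\perp I_2$. Then $K$ is tied, and all values of $Q$ on $L_5\cap K^\perp$ are divisible by $\varpi$.

The face of $K$ is an edge. Let $r$ be the root at one of its ends. If $r$ has colour $i$, then $B(r,\e_i)$ is a unit and $B(r,\e_j)=0$ for $j\ne i$. This is impossible, since $\e\in M_5$. So $r$ is uncoloured. Being orthogonal to $\e$, it lies in $U$, and therefore is not long at $\varpi$. Also $r'\in L_5\cap K^\perp$, so $\varpi$ divides $Q(r')/Q(r)$. But $\Sigma_0$ is $A_2$, $G_2$ or $H_3$, and all spherical diagrams obtained from these by adding one node have unit determinant at $\varpi$. This is a contradiction.

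\smallskip
Case 4: $n=10$, $b_5=1$, and $U\cong I_9\perp\langle c\rangle$ with $c$ a nonsquare. Take $K$ free in $I_9$, with $K_0=0$. Then no value of $Q$ on $L_5\cap K^\perp$ is the square of a unit. All the other $b_\p$ vanish, so every root orthogonal to $K$ has norm $\varpi$. By Lemma \ref{euler}, the four-dimensional face of $K$ has an uncoloured facet $\alpha$, and this facet has an uncoloured facet $r$. As $b_5=1$, the roots $r$ and $\alpha$ are proportional modulo $\varpi L_5$. So the projection $r'$ of $r$ to $\alpha^\perp$ lies in $\varpi L_5$. If the angle between the two mirrors is $\pi/m$, then $Q(r')=\varpi\sin^2(\pi/m)$, and this forces $m=5$. But then $Q(r'/\varpi)=(2\phi)^{-2}$ is the square of a unit, a contradiction.
\end{proof}

\section{Dimensions and ground fields of arithmetic reflection groups}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $k$ be the ground field of an arithmetic reflection group in $\HH^n$, $n\ge3$. Then its degree is bounded as follows:
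$$\begin{array}{c|ccccc}
n&3&4,5&6,7&8&\ge9\\ \hline
[k:\QQ]\le&5&4&3&2&1
\end{array}$$
In particular, there is no cocompact arithmetic reflection group in $\HH^n$ for $n\ge9$.
\end{theorem}

\begin{proof}
Assume that $d\ge2$. Let $L$ be given by Lemma \ref{reduced}, and put $R=R(P)$ for a chamber $P$. The least discriminants of totally real fields of degrees $3,4,5,6$ are $49,\,725,\,14641,\,300125$. The fields of discriminant $49$ and $14641$ have narrow class number one, and the next discriminants in their degrees are $81$ and $24217$ (see \cite{Voi} for the tables of fields).

\begin{lemma}\label{degree}
We have $d\le5$ if $n=3$, $d\le4$ if $n\ge4$, $d\le3$ if $n\ge6$, and $d\le2$ if $n\ge8$.
\end{lemma}

\begin{proof}
The ratio $A_{n+1}/A_n$ is less than $2.36,\,1.97,\,1.72$ for $n\ge4,6,8$ respectively. The number $D^{1/(2d)}$ exceeds these values for $d\ge5$, $d=4$, $d=3$ respectively. So the right side of \eqref{Phi} decreases with $n$ in these ranges, and it suffices to exclude the four rows of the following table. Its middle columns are upper bounds for $\log R$, which we justify below. Each of them contradicts the last column, which comes from \eqref{lower}.
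$$\begin{array}{l|c|cccc|c}
 &\log A_n&s\ge8&1\le s\le7&\substack{s=0\\ t\ge3}&\substack{s=0\\ t\le2}&\log R>\\ \hline
n=3,\ d\ge6&3.6758&1.27&0.73&1.10&1.24&1.30\\
n=4,\ d\ge5&3.9635&0&0&0&1.26&1.38\\
n=6,\ d=4&4.8851&0&0&-&1.24&1.67\\
n=8,\ d=3&5.4702&0&0&-&1.82&1.85
\end{array}$$

Put $A'=\log A_n+0.039$. For $s\ge8$, inequality \eqref{Phi} and parts (2) and (4) of Lemma \ref{fields} give
$$\log R\le1.224+(A'-0.123)d-\tfrac{n-1}2Z_1.$$
For $1\le s\le7$, parts (2) and (3) give
$$\log R\le(s+\tfrac d2)\log2+A'd-\tfrac n2Z_1.$$
For $s=0$ and $t\ge3$, which forces $d\ge6$, they give
$$\log R\le\tfrac d2\log2+A'd-\tfrac n2Z_2.$$
All three bounds decrease with $d$, and yield the first three of the middle columns.

Now let $s=0$ and $t\le2$. We bound $X$ from below by $Z_2$ if $t=2$. If $t\le1$ we use $Z_1$ for $d\ge7$, and the discriminants listed above for $d\le6$, taking $81$ and $24217$ when $t=1$. For $n=4,6,8$ the entries follow from \eqref{Phi} and part (1).

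For $n=3$ we also use the field $E$, which has signature $(2d-2,1)$. Put $Y=\log|D_E|=2X+\log f$. Then $c_\p=q^{-f_\p/2}c'_\p$, where $c'_\p=1+3/q$ if $\p$ ramifies in $E$, and $c'_\p\le C(q)$ otherwise. Theorem \ref{mass} reads
$$\log R\le t\log2+d\log A_3-\tfrac12(X+Y)+\sum_\p\log c'_\p.$$
Write $\frac12(X+Y)=0.45X+0.07X+0.49Y+0.01\log f$, and apply Theorem \ref{odl} to the second and third terms. A prime $\p$ then contributes at least
$$1.05\,w(q),\qquad0.07\,w(q)+0.49\,w(q^2),\qquad0.56\,w(q)+0.01\log q,$$
according as it is split, inert or ramified in $E$. By \eqref{primes} this is at least $\log c'_\p$, except possibly for unramified primes with $q>100$. Therefore
$$\log R\le t\log2-0.0868d+6.7429-0.45X.$$
With our lower bounds for $X$, this is largest for $d=6$, $t=1$, $D=300125$, where it is less than $1.24$.
\end{proof}

It remains to exclude real quadratic fields for $n\ge9$.

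\begin{lemma}\label{quadratic}
If $n\ge9$ and $d=2$, then $k=\QQ(\sqrt5)$.
\end{lemma}

\begin{proof}
Let $D\ge8$. Here $c_\p\le1+q^{-5}$, so $\prod c_\p\le\zeta(5)^2<1.08$. By genus theory $2^t\le\sqrt D$, and $t=0$ for $D=8$. We have $A_9<408.03$, $A_{10}<331.7$, and $A_{n+1}/A_n<1.55$ for $n\ge10$. So Theorem \ref{mass} gives $R<3.7$ if $n\ge10$, and $R<8.7$ if $n=9$ and $D\ge12$.

If $n=9$ and $D=8$, some finite prime ramifies in $E$, because the narrow class number is one. At that prime $c_\p\le q^{-f_\p/2}(1+3q^{-4})<0.6$. The product over the other primes is less than $1.04$, so $R<9$. All these bounds contradict \eqref{lower}.
\end{proof}

Let $k=\QQ(\sqrt5)$. Every prime has a totally positive generator, so by exchanging residue forms we may assume that $a_\p\ge b_\p$ for all $\p$.

Suppose that $n\ge11$. By Lemma \ref{embed}, $L$ contains a copy of $H_2$. A mirror crossing the subspace $H_2^\perp$ generates, together with $H_2$, a finite group of type $H_2+A_1$ or $H_3$. Either group has an element which acts on $H_2^\perp$ as the reflection in its intersection with that mirror; for $H_3$ it is the central element. So $L\cap H_2^\perp$ is reflective, and gives an arithmetic reflection group over $k$ in $\HH^{n-2}$. By induction we may therefore assume that $n=9$ or $n=10$.

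Let $n=10$. Theorem \ref{mass} gives $R\le35.2\prod c_\p$. We have $c_\p\le q^{-b/2}(1+3q^{-9/2})$ if $b\le1$, and $c_\p\le1.02/q$ if $b\ge2$. All norms are at least $4$, and $\prod(1+3q^{-9/2})<1.01$. So $\sum b_\p\ge2$ would give $R<9.1$, contrary to \eqref{lower}. Hence $\sum b_\p\le1$.

Let $n=9$. Then $R\le119.13\prod c_\p$. The number $q^{f_\p/2}c_\p$ is at most $1+q^{-5}$, $1+3q^{-4}$ or $1.1/q$, according as $b=0$, $b=1$ or $b\ge2$. Also $\prod(1+3q^{-4})<1.02$. The field $E$ has discriminant $-25f$, so $f\equiv0$ or $3\bmod4$ by Stickelberger's theorem. The norms of primes are $4,5,9,11,19,\dots$, and an even $f$ is divisible by $16$. Hence $f=11$ or $f\ge16$.

If $b_\p\ge2$ for some $\p$, then $R<133.7/(q\sqrt f)$. This is less than $9.15$ unless $q=4$ and $f=11$. In that case $E$ is the quartic field of discriminant $-275$, defined by $x^4-x^3+2x-1$, in which $2$ is inert. So $b_2$ is even, and exactly one of the residue forms at $2$ is split. With the exact densities, $c_2=4^{-b/2}+4^{-a/2}\le\frac14+\frac1{256}$. The other primes contribute less than $1.001/\sqrt{11}$, so $R<9.14$. Thus \eqref{lower} shows that all $b_\p\le1$. Finally, if $b_3=b_5=1$, then $f$ is a multiple of $45$, hence at least $45\cdot11$, and $R<6$. So $b_3b_5=0$.

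In both dimensions, Theorem \ref{golden} now says that $L$ is not reflective. This contradiction shows that $k=\QQ$ for $n\ge9$. An indefinite rational form in at least five variables is isotropic, so such a group is not cocompact.
\end{proof}

\section{Conclusion}

Together with the examples of \cite{Bug} and the theorem of \cite{Ess}, Theorem \ref{main} determines the dimensions of arithmetic reflection groups: $n\le8$ in the cocompact case, and $n\le19$ or $n=21$ otherwise. The proof uses arithmeticity throughout, and says nothing about nonarithmetic compact Coxeter polyhedra.

We do not claim that the degree bounds for $n\le7$ are sharp. For Kleinian groups the bound is within one of the truth, as the following example shows. Put $\sigma=2\cos(\pi/30)$ and $\eta=2\cos(7\pi/15)$. Consider vectors $r_1,\dots,r_6$ with $Q(r_i)=1$, forming a chain with labels $5,3,30,3,5$, and with the further products
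$$B(r_1,r_5)=B(r_2,r_6)=-\sigma(2+\eta),\qquad B(r_1,r_6)=-\sigma(1+\eta).$$
All remaining products are zero. A computation shows that this Gram matrix has rank four. The vectors $r_2,\dots,r_5$ have Gram determinant $9-4\sigma^2<0$, so the signature is $(3,1)$. Each of the twelve spherical pairs lies in exactly two of the eight spherical triples, so the polyhedron is compact. The cyclic products are algebraic integers, and they generate the quartic field $\QQ(\cos(\pi/15))$. The three other conjugates of $\sigma^2$ are less than $9/4$, so the conjugate forms are definite. By Vinberg's criterion \cite{Vin67}, the reflection group is arithmetic.

So the largest degree of the ground field of an arithmetic Kleinian reflection group is $4$ or $5$. Our estimates do not rule out quintic fields of small discriminant, particularly those with even narrow class number. A natural next step is to evaluate \eqref{exact} over these fields, and to run Vinberg's algorithm on any lattices that survive. We expect the following answer.

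\begin{conjecture}
The ground field of an arithmetic reflection group in $\HH^3$ has degree at most $4$.
\end{conjecture}

\end{document}
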